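# Oscillatory integral operators with degeneracies of arbitrary order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain the sharp $L^2$ bounds for oscillatory and Fourier integral operators whose canonical relation has corank one singularities of any finite type, on one side or on both. This proves, in all dimensions, conjectures stated by Greenleaf and Seeger on one-sided Morin singularities, averages over curves and restricted X-ray transforms. For an arbitrary smooth phase of corank one we show that the exponent of decay is given by a Newton polygon.

## Introduction

Fix open sets $\Omega_L,\Omega_R\subset\mathbb R^d$, a real phase $\Phi\in C^\infty(\Omega_L\times\Omega_R)$ and an amplitude $\sigma\in C_0^\infty(\Omega_L\times\Omega_R)$. We study the decay, as $\lambda\to\infty$, of the $L^2$ operator norm of
$$T_\lambda f(x)=\int e^{i\lambda\Phi(x,z)}\sigma(x,z)f(z)\,dz.\tag{1.1}$$
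The canonical relation $\mathcal C=\{(x,\Phi_x,z,-\Phi_z)\}$ has the projections
$$\pi_L:(x,z)\mapsto(x,\Phi_x),\qquad \pi_R:(x,z)\mapsto(z,-\Phi_z),$$
which are singular where $h=\det\Phi_{xz}$ vanishes. We assume throughout that $\operatorname{rank}\Phi_{xz}\ge d-1$.

If $h\ne0$, Hörmander's theorem [10] gives $\|T_\lambda\|=O(\lambda^{-d/2})$. For $d=1$ the decay is governed by the Newton polygon of $\Phi$. This is due to Phong and Stein [16] for analytic phases, and to Seeger [18], Rychkov [17] and Greenblatt [5], with increasing precision, for smooth ones. For recent work in $2+1$ variables see [12], [20].

In higher dimensions one looks for bounds $O(\lambda^{-(d-1)/2-\kappa})$. Two-sided folds give $\kappa=1/3$ ([13], [15]; see also [4]), and one-sided folds give $\kappa=1/4$ [6]. Comech [2] found the sharp exponent for a fold paired with a projection of finite type. Greenleaf and Seeger obtained $\kappa=1/6$ for one-sided cusps [7]. In [8] they proved $\kappa=1/4$ for two-sided cusps, removing an $\varepsilon$ from a result of Comech and Cuccagna [3], and deduced $\kappa=1/8$ for one-sided swallowtails. To our knowledge these are the highest orders that have been treated in general. Part (i) of the following theorem is the conjecture stated in [8].

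**Theorem.** *Let $r\ge1$.*

*(i) If one of $\pi_L,\pi_R$ has only Morin singularities $S_{1_k,0}$ with $k\le r$, then $\|T_\lambda\|=O(\lambda^{-(d-1)/2-1/(2r+2)})$.*

*(ii) If both projections have this property, then $\|T_\lambda\|=O(\lambda^{-(d-1)/2-1/(r+2)})$.*

We need only finite type conditions. A *kernel field* for $\pi_L$ is a nonvanishing vector field $V_L$ such that $D\pi_L V_L$ is $h$ times a smooth vector-valued function. Such fields exist locally, and any other one has the form $gV_L+hW$. Kernel fields $V_R$ for $\pi_R$ are defined likewise. As in [8], $\pi_L$ is of *type $k$* at $P$ if $k$ is the least integer with $V_L^kh(P)\neq0$. An $S_{1_k,0}$ singularity is of type $k$.

**Theorem 1.1.** *Let $l,r\ge1$. If $\pi_L$ is of type $\le l$ and $\pi_R$ is of type $\le r$, then*
$$\|T_\lambda\|=O\big(\lambda^{-\frac{d-1}2-\frac{l+r}{2(l+r+lr)}}\big).$$

**Theorem 1.2.** *If one of $\pi_L,\pi_R$ is of type $\le r$, then*
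$$\|T_\lambda\|=O\big(\lambda^{-\frac{d-1}2-\frac1{2r+2}}\big).$$

In [8] these are proved for $l=r=2$ and for $r=3$ respectively, the latter under the extra hypothesis that $dh\ne0$ where $h=0$. Write $x=(x',s)$ and $z=(z',t)$. The phases $\langle x',z'\rangle+s^{r+1}t+st^{l+1}$ and $\langle x',z'\rangle+s^{r+1}t$ show, by scaling, that the exponents are sharp.

To find the exponent of an individual phase we use mixed derivatives, following [9, §§2.5, 3]. Put $V_1=V_R$ and $V_2=V_L$. For a possibly empty word $w=j_1\dots j_k$ in the letters $1,2$, let $|w|=k$ and $V_w=V_{j_1}\cdots V_{j_k}$. Let $\deg w=(a_w,b_w)$, where $a_w-1$ counts the letters $1$ and $b_w-1$ counts the letters $2$.

**Definition.** A word $w$ is *active* at $P$ if $V_wh(P)\ne0$. The Newton polygon $\mathcal N(P)$ is the convex hull of the quadrants $\deg w+[0,\infty)^2$ with $w$ active. Let $\Delta(P)\in[1,\infty]$ be the infimum of all $\Delta$ with $(\Delta,\Delta)\in\mathcal N(P)$.

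Suppose $h(P)=0$, and change the kernel fields or multiply $h$ by a nonvanishing function. By induction, $V_wh$ is replaced by a nonvanishing multiple of itself plus multiples of $V_{w'}h$, where $w'$ is shorter and $\deg w'\le\deg w$ componentwise. So the types, the polygon and the active words on its compact edges are invariant.

**Theorem 1.3.** *Let $\Delta=\Delta(P)$, and let $\sigma$ be supported sufficiently near $P$.*

*(i) $\|T_\lambda\|=O(\lambda^{-\frac{d-1}2-\frac1{2\Delta}+\varepsilon})$ for every $\varepsilon>0$.*

*(ii) Suppose $(\Delta,\Delta)$ is interior to a compact edge of $\mathcal N(P)$, and each of the letters $1,2$ begins some active word with degree on that edge. Then (i) holds with $\varepsilon=0$.*

*(iii) If $\sigma(P)\ne0$, then $\|T_\lambda\|\ge c_\varepsilon\lambda^{-\frac{d-1}2-\frac1{2\Delta}-\varepsilon}$ for large $\lambda$. One can take $\varepsilon=0$ if $(\Delta,\Delta)$ is a vertex or lies on a compact edge.*

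For Fourier integral operators in two dimensions, (i) is [9, Theorem 3.1]. We do not know whether the $\varepsilon$ in (i) can be removed for every smooth phase.

The passage to Fourier integral operators in [6] and [9, §§1.2–1.3] uses canonical transformations on each side, which preserve types and polygons. It gives the following corollary.

**Theorem 1.4.** *Let $C\subset(T^*\Omega_L\setminus0)\times(T^*\Omega_R\setminus0)$ be a homogeneous canonical relation whose projections have corank $\le1$. Every operator in $I^\mu(\Omega_L,\Omega_R;C)$ maps $L^2_{\alpha,\mathrm{comp}}$ to $L^2_{\alpha-\mu-\gamma,\mathrm{loc}}$, where*

*(i) $\gamma=\frac{lr}{2(l+r+lr)}$ if the projections are of types $\le l$ and $\le r$;*

*(ii) $\gamma=\frac r{2r+2}$ if one projection is of type $\le r$;*

*(iii) $\gamma>\frac12-\frac1{2\Delta}$ if $\Delta(P)\le\Delta$ on $C$.*

**Remarks. 1.** Let $\Gamma$ be a curve in $\mathbb R^d$ with $\Gamma',\dots,\Gamma^{(d)}$ linearly independent. For averages over a small variable perturbation of the family $x+\Gamma$, both projections are of type $\le d-2$. These averages therefore map $L^2_{\mathrm{comp}}$ to $L^2_{1/d,\mathrm{loc}}$. This is conjectured in [9, §2.3.1] and was known for $d\le4$.

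**2.** The X-ray transform restricted to a well-curved line complex in $\mathbb R^d$ has $\pi_R$ of type $\le d-2$, so it gains $1/(2d-2)$ derivatives in $L^2$. This is conjectured in [9, §2.3.3] and was known for $d\le5$.

**3.** The proof in [8] decomposes the amplitude according to the size of $h$, down to $|h|\approx\lambda^{-1/2}$. Higher types require finer scales. We reach them by replacing the functions $V_wh$ with iterated commutators of two self-adjoint operators, and by localizing with functions of these commutators. The two operators are rescaled independently, as vector fields are in [18] and in the work of Tao and Wright [19].

## 2. Bounds for operators with two-sided and mixed type conditions

Let $X_1,X_2$ be bounded self-adjoint operators on a Hilbert space. Put
$$D_jB=i[X_j,B],\qquad D_w=D_{j_1}\cdots D_{j_k},\qquad Z=i[X_1,X_2],\qquad Z_w=D_wZ.$$
Replacing $X_j$ by $\delta_jX_j$ multiplies $Z_w$ by $\delta^w:=\delta_1^{a_w}\delta_2^{b_w}$. By the Jacobi identity,
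$$i[Z_w,\cdot\,]\ \text{ is a universal linear combination of the }D_{w'}\text{ with }|w'|=|w|+2.\tag{2.1}$$
Write $\langle X\rangle=(I+X^2)^{1/2}$ and $\|u\|_X=\|\langle X\rangle u\|$. We shall estimate
$$\mathcal A(G;X_1,X_2)=\|\langle X_2\rangle^{-1}G\langle X_1\rangle^{-1}\|,$$
which is the best constant in $|\langle Gu,v\rangle|\le\mathcal A\,\|u\|_{X_1}\|v\|_{X_2}$.

All operators may depend on parameters, and $O(\cdot)$ refers to the operator norm. Constants in hypotheses may depend on the word $w$. Constants in conclusions depend on those in the hypotheses and on the fixed exponents, but never on $\|X_j\|$.

Call $B$ *regular* if $D_wB=O(1)$ for every word $w$, including the empty one. Regular operators form a $*$-algebra. They satisfy $[Z_w,B]=O(1)$ and $\|Bu\|_{X_j}\lesssim\|u\|_{X_j}$. They remain regular when the $X_j$ are multiplied by numbers in $(0,1]$.

Our main technical results are the following two theorems, in which $\lambda\ge2$.

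**Theorem 2.1.** *Let $\Delta\ge1$. Suppose that $F$ is regular, that $Z_w=O(\lambda)$ for $|w|>N_0$, and that for all $\delta\in(0,1]^2$ and all $u$,*
$$\lambda(\delta_1\delta_2)^\Delta\|Fu\|\lesssim\|u\|+\sum_{|w|\le N_0}\delta^w\|Z_wu\|.\tag{2.2}$$
*Then for each $\varepsilon>0$ there is $M=M(\varepsilon)$ with $\mathcal A(F^M;X_1,X_2)\lesssim\lambda^{-1/(2\Delta)+\varepsilon}$.*

Call $w$ *elliptic* if $\lambda\|Fu\|\lesssim\|Z_wu\|+\|u\|$. For a finite set $\mathcal W$ of words and $\delta\in(0,1]^2$, taking logarithms shows that
$$(\Delta,\Delta)\in\operatorname{conv}(\deg\mathcal W)+[0,\infty)^2\quad\Longrightarrow\quad(\delta_1\delta_2)^\Delta\le\max_{w\in\mathcal W}\delta^w.\tag{2.3}$$

**Theorem 2.2.** *Let $\alpha,\beta>0$ and $\omega(w)=\alpha a_w+\beta b_w$. Suppose that $F$ is regular and self-adjoint and that $Z_w=O(\lambda)$ for all $w$. Suppose that the elliptic words with $\omega(w)=1$ include one with $a_w>b_w$, one with $a_w<b_w$, one beginning with $1$, and one beginning with $2$. Then for some $M=M(\alpha,\beta)$,*
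$$\mathcal A(F^M;X_1,X_2)\lesssim\lambda^{-(\alpha+\beta)/2}.$$

### Reduction to a pair of operators

Let $n=d-1$. After translating, permuting coordinates and subtracting a linear function from $\Phi$, we have $P=0$, $d\Phi(0)=0$ and $\det\Phi_{x'z'}(0)\ne0$. Then $\iota(x,z)=(x,\Phi_{x'},t)$ is a local diffeomorphism. Hence there is a real $p\in C_0^\infty$ with
$$p(x,\Phi_{x'},t)=\Phi_s\quad\text{near }0.\tag{2.4}$$
On $T^*\mathbb R^{d+1}$, with coordinates $(x,t;\xi,\tau)$, let
$$p_1=\xi_d-p(x,\xi',t),\qquad p_2=\tau,\qquad q_w=H_{p_{j_1}}\cdots H_{p_{j_k}}\{p_1,p_2\},$$
where $H_a=\{a,\cdot\}$ is the Hamilton field. The $q_w$ depend only on $(x,\xi',t)$.

Define $V_1$ by $V_1z=0$, $V_1\Phi_{z'}=0$, $V_1s=1$, and $V_2$ by $V_2x=0$, $V_2\Phi_{x'}=0$, $V_2t=1$. These are kernel fields, because $V_1\Phi_t=V_2\Phi_s=h/\det\Phi_{x'z'}$. Differentiating (2.4) in $z'$ gives $V_1x'=-p_{\xi'}$, and differentiating it in $x'$ then gives $V_1\Phi_{x'}=p_{x'}$. So $\iota$ carries $V_j$ to $H_{p_j}$, acting on functions of $(x,\xi',t)$. Since $\{p_1,p_2\}=p_t$,
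$$q_w\circ\iota=V_w(h/\det\Phi_{x'z'}).\tag{2.5}$$

Let $\operatorname{Op}$ denote Weyl quantization with semiclassical parameter $1/\lambda$. We use its standard calculus [21, Ch. 4]. Let $S_{s,t}$ be the operator on $L^2(\mathbb R^n)$ with kernel $\lambda^{n/2}e^{i\lambda\Phi}\sigma$. Hörmander's theorem and stationary phase give
$$S_{s,t}=O(1),\qquad\partial_sS_{s,t}=i\lambda\operatorname{Op}(p)S_{s,t}+O(1),\qquad S_{s,t}S_{s,t}^*=\operatorname{Op}(c)+O(\lambda^{-1}),\tag{2.6}$$
where $c\circ\iota=(2\pi)^n|\sigma|^2/|\det\Phi_{x'z'}|$.

Choose real $\chi,\tilde\chi\in C_0^\infty(T^*\mathbb R^{d+1})$ with $\chi=1$ near $0$ and $\tilde\chi=1$ near $\operatorname{supp}\chi$. Set
$$F=\operatorname{Op}(\chi),\qquad X_j=\lambda\operatorname{Op}(\tilde\chi p_j).\tag{2.7}$$
Then $F$ is regular, $Z_w=O(\lambda)$, and $\lambda^{-1}Z_w$ has principal symbol $q_w$ on $\operatorname{supp}\chi$. If $q_w\ne0$ there, then $F=\operatorname{Op}(\chi/q_w)\lambda^{-1}Z_w+O(\lambda^{-1})$, so $w$ is elliptic.

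**Lemma 2.3.** *If $\operatorname{supp}\sigma$ is close enough to $0$, depending on $\chi$, then for every $M$,*
$$\lambda^{n/2}\|T_\lambda\|\lesssim\mathcal A(F^M;X_1,X_2)+\lambda^{-1}.$$

*Proof.* Let $\|f\|=\|g\|=1$. Put $u(x,t)=S_{s,t}[f(\cdot,t)](x')$ and $v(x,t)=\chi_0(t)g(x)$, where $\chi_0\in C_0^\infty(\mathbb R)$ equals $1$ on the $t$-support of $\sigma$. Then $\langle u,v\rangle=\lambda^{n/2}\langle T_\lambda f,g\rangle$. By (2.6), the functions $u$, $\lambda\operatorname{Op}(p_1)u$, $v$ and $\lambda\operatorname{Op}(p_2)v$ are bounded in $L^2$. Since $X_jF=\lambda F\operatorname{Op}(p_j)+O(1)$, we get $\|Fu\|_{X_1}+\|Fv\|_{X_2}\lesssim1$.

Take real cutoffs $\chi_1(x,\xi,t)$ and $\chi_2(\tau)$, equal to $1$ near $0$, with $\chi=1$ on $\operatorname{supp}\chi_1\chi_2$. If $\chi_1(x,\Phi_x,t)=1$ near $\operatorname{supp}\sigma$, stationary phase gives $\operatorname{Op}(\chi_1)u=u+O(\lambda^{-1})$. Also $\operatorname{Op}(\chi_2)v=v+O(\lambda^{-1})$ and $\operatorname{Op}(\chi_2)(I-F^{M+2})\operatorname{Op}(\chi_1)=O(\lambda^{-1})$. Hence $\langle u,v\rangle=\langle F^MFu,Fv\rangle+O(\lambda^{-1})$. ∎

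**Proof of Theorems 1.1 and 1.3(i), (ii).** By (2.5), any finite set of words with $V_w(h/\det\Phi_{x'z'})(P)\ne0$ is elliptic once $\operatorname{supp}\chi$ is small. Finitely many such words generate $\mathcal N(P)$. So Theorem 1.3(i) follows from (2.3), Theorem 2.1 and Lemma 2.3; if $\Delta=\infty$ the lemma alone suffices. For Theorem 1.3(ii), apply Theorem 2.2 with the line $\alpha a+\beta b=1$ containing the edge, for which $\alpha+\beta=1/\Delta$.

For Theorem 1.1 we localize near a point $P$. If $h(P)\ne0$, we use [10]. Otherwise we may assume that the types at $P$ are exactly $l,r\ge1$, since lower types give a better exponent. Apply Theorem 2.2 to the words $1^r$ and $2^l$, with $\alpha=l/(l+r+lr)$ and $\beta=r/(l+r+lr)$. ∎

### Basic estimates

We return to the abstract setting. Theorem 2.1 rests on the following inequality between scales.

**Proposition 2.4.** *Fix $M,N\ge1$ and $0<\varepsilon<1/2$. Let $F$ be regular and let $Z_w=O(1)$ for $|w|>N$. Let $\Lambda\ge2$ and $L=\Lambda^2I+\sum_{|w|\le N}Z_w^2$, and suppose $\|\Lambda^2FL^{-1}\|^M\lesssim\Lambda^{-1}$. Then*
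$$\mathcal A(F^M;X_1,X_2)\le\frac12\sup_{\theta\in(0,1]^2}(\theta_1\theta_2)^{\frac12-\varepsilon}\mathcal A(F^M;\theta_1X_1,\theta_2X_2)+C\Big(\frac{\log\Lambda}\Lambda\Big)^{1/2}.$$

In the next two propositions we assume the hypotheses of Theorem 2.2. Let $\kappa=(\alpha+\beta)/2$. For $2/\lambda\le\rho\le1$ set
$$z_w=\lambda^{-1}\rho^{\omega(w)-1}Z_w,\qquad\Pi_\rho=\Big(I+\sum_{\omega(w)<1}z_w^2\Big)^{-1},\qquad|u|_\rho=\|\Pi_\rho^{1/2}u\|.$$

**Proposition 2.5.** $|Fu|_\rho\lesssim\rho^{\alpha/2}\|u\|_{X_1}$ *and* $|Fv|_\rho\lesssim\rho^{\beta/2}\|v\|_{X_2}$.

**Proposition 2.6.** *There are $M$ and $\kappa'>\kappa$ such that the operators $\Gamma_\rho=I-(I-\Pi_\rho^2)^M$ satisfy*
$$\mathcal A(F^M(I-\Gamma_1);X_1,X_2)\lesssim\lambda^{-\kappa'},\qquad|\langle F^M\Gamma_\rho u,v\rangle|\lesssim|u|_\rho|v|_\rho,\tag{2.8}$$
*and, for $\rho\le1/2$,*
$$|\langle F^M(\Gamma_{2\rho}-\Gamma_\rho)u,v\rangle|\lesssim(\lambda\rho)^{-\kappa'}\big(|u|_\rho+\rho^\alpha\|X_1u\|\big)\big(|v|_\rho+\rho^\beta\|X_2v\|\big).\tag{2.9}$$

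These propositions are proved in §3. We first deduce the two theorems.

**Proof of Theorem 2.1.** Let $0<\varepsilon<1/2$, and take $M\ge1/\varepsilon$ and $N\ge\max(N_0,1/\varepsilon)$. For $0<\delta_1,\delta_2\le\lambda^{-\varepsilon}$ put
$$m(\delta)=(\delta_1\delta_2)^{\frac12-\varepsilon}\mathcal A(F^M;\delta_1X_1,\delta_2X_2),\qquad m^*=\sup_\delta m(\delta)<\infty.$$
Let $\Lambda=\lambda^{1-\varepsilon}(\delta_1\delta_2)^\Delta$ and $\gamma=(\frac12-\varepsilon)/\Delta<\frac12$, so that $(\delta_1\delta_2)^{1/2-\varepsilon}=\lambda^{-(1-\varepsilon)\gamma}\Lambda^\gamma$. If $\Lambda<2$, then $m(\delta)\lesssim\lambda^{-(1-\varepsilon)\gamma}$.

If $\Lambda\ge2$, apply Proposition 2.4 to the pair $\delta_1X_1,\delta_2X_2$. Its commutators $\delta^wZ_w$ are $O(1)$ for $|w|>N$. By (2.2), $\lambda^\varepsilon\Lambda\|Fu\|\lesssim\|L^{1/2}u\|$. Hence $\|\Lambda^2FL^{-1}\|^M\lesssim\lambda^{-\varepsilon M}\le\Lambda^{-1}$, as required. We obtain
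$$m(\delta)\le\tfrac12m^*+C\lambda^{-(1-\varepsilon)\gamma}\Lambda^{\gamma-1/2}(\log\Lambda)^{1/2}.$$
Together the two cases give $m^*\lesssim\lambda^{-(1-\varepsilon)\gamma}$. Finally,
$$\mathcal A(F^M;X_1,X_2)\le\mathcal A(F^M;\lambda^{-\varepsilon}X_1,\lambda^{-\varepsilon}X_2)\le\lambda^\varepsilon m^*\lesssim\lambda^{-1/(2\Delta)+3\varepsilon}.\qquad∎$$

**Proof of Theorem 2.2.** Let $\rho_0$ be the dyadic number with $2\le\lambda\rho_0<4$, and write
$$I=(I-\Gamma_1)+\sum_{\rho_0\le\rho\le1/2}(\Gamma_{2\rho}-\Gamma_\rho)+\Gamma_{\rho_0},$$
with $\rho$ dyadic. Apply Proposition 2.6 to the vectors $Fu,Fv$, and then use Proposition 2.5. This gives
$$\mathcal A(F^{M+2};X_1,X_2)\lesssim\lambda^{-\kappa'}+\sum_{\rho\ge\rho_0}(\lambda\rho)^{-\kappa'}\rho^\kappa+\rho_0^\kappa\lesssim\lambda^{-\kappa}.\qquad∎$$

## 3. Proofs of the Propositions

### Preliminaries

The first lemma is in the spirit of Kato's theory of smooth operators [11]. Let
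$$X(t)=e^{itX_2}X_1e^{-itX_2}=X_1-\int_0^te^{t'D_2}Z\,dt'.\tag{3.1}$$

**Lemma 3.1.** *Let $0<\eta\le1$.*

*(i) For bounded $B$ and bounded self-adjoint $X$,*
$$\|B\langle X\rangle^{-1}\|^2\le\frac2\eta\Big\|\int_0^\eta e^{-isX}B^*Be^{isX}ds\Big\|.$$

*(ii) If $G$ is self-adjoint and $\|G\|+\|D_1G\|\lesssim1$, then*
$$\mathcal A(G;X_1,X_2)^2\lesssim\frac1\eta\int_{-\eta}^\eta\mathcal A(G;X_1,X(t))\,dt.$$

*Proof.* Integrating the derivative of $(1-s/\eta)e^{isX}u$ gives
$$u=\int_0^\eta e^{isX}\big(\eta^{-1}u-i(1-s/\eta)Xu\big)\,ds.$$
Apply $B$ and use the Cauchy–Schwarz inequality to get (i).

For (ii) take $B=\langle X_1\rangle^{-1}G$ and $X=X_2$. The integral in (i) is $K^*K$, where $Ku=(Be^{isX_2}u)_{0\le s\le\eta}$. By Schur's test, $\|KK^*\|\le\int_{-\eta}^\eta\|Be^{itX_2}B^*\|\,dt$. Now use $B^*=\langle X_1\rangle^{-1}O(1)$ and $e^{itX_2}\langle X_1\rangle^{-1}=\langle X(t)\rangle^{-1}e^{itX_2}$. ∎

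Next assume the hypotheses of Proposition 2.4. Let $\mathcal I$ consist of the words of length $\le N$ and one more index $*$. Put $Z_*=\Lambda I$, so that $L=\sum_{\mu\in\mathcal I}Z_\mu^2$.

Let $\mathbb P$ be the projective space of $\mathbb R^{\mathcal I}$, with homogeneous coordinates $\zeta_\mu$. We set $\zeta_w=0$ for $|w|>N$. Define nilpotent matrices $J_1,J_2$ by $(J_j\zeta)_w=\zeta_{jw}$ and $(J_j\zeta)_*=0$. The flows $e^{sJ_j}$ induce flows $\varphi_j^s$ on $\mathbb P$, with generators $W_j$. Put
$$y_{\mu\nu}=\zeta_\mu\zeta_\nu/|\zeta|^2,\qquad Y_{\mu\nu}=Z_\mu L^{-1}Z_\nu.$$
We write $\equiv$ for equality modulo $O(\Lambda^{-1})$.

**Lemma 3.2.** *There is a linear map $Q$ from real functions in $C^\infty(\mathbb P)$ to self-adjoint operators with the following properties.*

*(i) $Q(1)\equiv I$, $\ Q(y_{\mu\nu})\equiv Y_{\mu\nu}$, $\ Q(a)Q(b)\equiv Q(ab)$ and $FQ(a)\equiv Q(a)F$.*

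*(ii) $D_jQ(a)\equiv Q(W_ja)$, and $e^{isX_j}Q(a)e^{-isX_j}\equiv Q(a\circ\varphi_j^s)$ for $|s|\le1$.*

*(iii) If $\max a<c$, then $Q(a)\le(c+O(\Lambda^{-1}))I$.*

*The errors in (i) and (ii) are uniform for $a,b$ in bounded subsets of $C^\infty(\mathbb P)$.*

*Proof.* Let $R=L^{-1/2}$, so that $\|Z_\mu R\|\le1$ and $\|R\|\le\Lambda^{-1}$. By (2.1), $[Z_\mu,Z_\nu]$ is a linear combination of the $Z_\gamma$, $\gamma\in\mathcal I$, plus $O(1)$. Its products with $R$ on either side are therefore $O(1)$. For any derivation $D=i[B,\cdot\,]$,
$$DY_{\mu\nu}=(DZ_\mu)L^{-1}Z_\nu+Z_\mu L^{-1}DZ_\nu-\sum_\gamma Z_\mu L^{-1}\big((DZ_\gamma)Z_\gamma+Z_\gamma DZ_\gamma\big)L^{-1}Z_\nu.\tag{3.2}$$
Thus $\|DY_{\mu\nu}\|\lesssim\max_\gamma(\|(DZ_\gamma)R\|+\|R\,DZ_\gamma\|)$. Taking $B=Z_\gamma$ gives $[Z_\gamma,Y_{\mu\nu}]=O(1)$. Taking next $B=Y_{\mu'\nu'}$ or $B=F$ gives
$$[Y_{\mu'\nu'},Y_{\mu\nu}]\equiv0,\qquad[F,Y_{\mu\nu}]\equiv0.\tag{3.3}$$
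Moreover $[Z_\mu,L^{-1}]Z_\nu=-R\,(R[Z_\mu,L]R)\,RZ_\nu\equiv0$, so $Y_{\mu\nu}\equiv L^{-1}Z_\mu Z_\nu$. Hence the operator matrix $Y$ satisfies
$$Y_{\mu\nu}\equiv Y_{\nu\mu}=Y_{\mu\nu}^*,\qquad\sum_\mu Y_{\mu\mu}\equiv I,\qquad Y^2=Y.\tag{3.4}$$

Let $\mathbf Y$ be the tuple of self-adjoint contractions $\frac12(Y_{\mu\nu}+Y_{\nu\mu})$. For a test function $f(y)=\int\hat f(\tau)e^{i\tau\cdot y}d\tau$ on the space of real symmetric matrices, let $f(\mathbf Y)=\int\hat f(\tau)e^{i\tau\cdot\mathbf Y}d\tau$. This is Anderson's Weyl calculus [1]. By the Paley–Wiener theorem, the distribution $f\mapsto f(\mathbf Y)$ is supported in a fixed cube. So it extends to all smooth $f$, and it sends $1$ to $I$ and the coordinates to the entries of $\mathbf Y$.

For self-adjoint $A,B$ one has $\|e^{iA}e^{iB}-e^{i(A+B)}\|\le\frac12\|[A,B]\|$. Thus (3.3) gives $f(\mathbf Y)g(\mathbf Y)\equiv(fg)(\mathbf Y)$. By Duhamel's formula it also gives $[F,f(\mathbf Y)]\equiv0$.

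The functions $y_{\mu\nu}$ embed $\mathbb P$ as the set of symmetric matrices with $y^2-y=0$ and $\operatorname{tr}y-1=0$. The differentials of these equations span the conormal space, as one checks at $y=\operatorname{diag}(1,0,\dots,0)$. So a smooth $f$ vanishing on $\mathbb P$ is a combination of their left sides with smooth coefficients, and (3.4) yields $f(\mathbf Y)\equiv0$. Define $Q(a)=f(\mathbf Y)$, where $f$ is obtained from $a$ by a fixed continuous linear extension operator. This proves (i). For (iii), write $c-a=b^2$.

Since $D_jZ_\mu=\sum_\nu(J_j)_{\mu\nu}Z_\nu+O(1)$, formula (3.2) gives
$$D_jY\equiv J_jY+YJ_j^T-Y(J_j+J_j^T)Y.$$
The same polynomial in $y$ equals $W_jy$, so $D_jY_{\mu\nu}\equiv Q(W_jy_{\mu\nu})$. These operators commute with $\mathbf Y$ modulo $O(\Lambda^{-1})$, and Duhamel's formula gives
$$D_je^{i\tau\cdot\mathbf Y}=i(\tau\cdot D_j\mathbf Y)e^{i\tau\cdot\mathbf Y}+O(|\tau|^2\Lambda^{-1}).$$
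Integrating against $\hat f$ proves the first part of (ii). The second part follows by differentiating $e^{is'X_j}Q(a\circ\varphi_j^{s-s'})e^{-is'X_j}$ in $s'$. ∎

For $0<\theta\le1$, call a real $b\in C^\infty(\mathbb P)$ *$(j,\theta)$-thin* if $|b|\le1$ and
$$\int_{-1}^1\big(b^2+\theta^2(W_jb)^2\big)\circ\varphi_j^s\,ds\le\theta\quad\text{on }\mathbb P.$$
Consider finite sums $a=\sum_k\gamma_kb_kc_k$, where $\gamma_k\in\mathbb R$, $b_k$ is $(1,\theta_{1k})$-thin and $c_k$ is $(2,\theta_{2k})$-thin. The *cost* of such a sum is $\sum_k|\gamma_k|(\theta_{1k}\theta_{2k})^\varepsilon$. A compact set $E\subset\mathbb P$ is *negligible* if there are sums of arbitrarily small cost, each equal to $1$ on some neighborhood of $E$.

**Lemma 3.3.** *The set $\Sigma=\{\zeta_*=\zeta_\emptyset=0\}$ is negligible.*

*Proof.* We first show that a compact subset $E$ of $\{\zeta_w=0,\ \zeta_{jw}\ne0\}$ is negligible. By symmetry let $j=2$. We use the fact that a real polynomial $q$ of degree $\le N$ satisfies
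$$|\{s:|q(s)|\le A,\ |q'(s)|\ge B\}|\le2NA/B.\tag{3.5}$$
Along an orbit $e^{sJ_j}\zeta$ with $|\zeta|=1$ and $|s|\le1$, the norm stays comparable to $1$. Each coordinate $\zeta_{w'}$ is such a polynomial in $s$, with derivative $\zeta_{jw'}$.

Let $\psi$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\chi_E$ be a cutoff equal to $1$ near $E$ and supported in $\{\zeta_{2w}\ne0\}$. Put $g_i=\zeta_{1^iw}/|\zeta|$. For $K=2^k$ and $0\le m\le k$ define
$$c=\chi_E\,\psi(Kg_0/2),\qquad e_m=\prod_{i=0}^N\psi(K2^{-im}g_i),\qquad b_0=e_0,\qquad b_m=e_m-e_{m-1}\ \ (m\ge1).$$
Since $|g_i|\le1$, we have $e_k=\psi(Kg_0)$. Hence $\sum_mb_mc=\chi_E\psi(Kg_0)$, which equals $1$ near $E$.

We have $|W_2c|\lesssim K$. By (3.5), a $\varphi_2$-orbit spends time $O(1/K)$ in $\operatorname{supp}c$ for $|s|\le1$. So $c$ is a bounded multiple of a $(2,1/K)$-thin function.

Let $\theta=2^{-m}$. On $\operatorname{supp}b_m$ we have $K\theta^i|g_i|\le2$ for all $i$. Since $W_1g_i=g_{i+1}+O(|g_i|)$, it follows that $|\theta W_1b_m|\lesssim1$. If $m\ge1$, each point of $\operatorname{supp}b_m$ also satisfies $K(2\theta)^i|g_i|\ge1$ for some $i\ge1$. Applying (3.5) to $\zeta_{1^{i-1}w}$ shows that a $\varphi_1$-orbit spends time $O(\theta)$ in $\operatorname{supp}b_m$ for $|s|\le1$. For $m=0$ this is trivial. So $b_m$ is a bounded multiple of a $(1,\theta)$-thin function. The total cost is $O((k+1)2^{-k\varepsilon})$, which tends to $0$.

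Next let $E'\subset E$ be compact, and suppose that $E'$ and all compact subsets of $E\setminus E'$ are negligible. Then $E$ is negligible. Indeed, first choose $a_1=1$ near $E'$, of small cost. Then choose $a_2=1$ near $E\cap\operatorname{supp}(1-a_1)$. The function $a_1+(1-a_1)a_2$ equals $1$ near $E$. Multiplying by the fixed smooth function $1-a_1$ increases costs by at most a fixed factor, so the second term can also be given small cost. In particular, finite unions of negligible sets are negligible.

Finally let $\Sigma_k=\{\zeta_*=0,\ \zeta_w=0\text{ for }|w|\le k\}$. A compact subset of $\Sigma_k\setminus\Sigma_{k+1}$ is a finite union of sets of the kind treated first. Since $\Sigma_N$ is empty and $\Sigma_0=\Sigma$, descending induction on $k$ completes the proof. ∎

### Proof of Proposition 2.4

Choose $a=\sum\gamma_kb_kc_k$ of cost $\le1/72$ with $a=1$ near $\Sigma$. Write $1=a+a'+a''$, with $a'$ supported in $\{\zeta_\emptyset\ne0\}$ and $a''$ supported in $\{\zeta_*\ne0\}$. These functions depend only on $N$ and $\varepsilon$. Since $I\equiv Q(a)+Q(a')+Q(a'')$, it suffices to estimate three terms.

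*The term $a$.* Let $b$ be $(j,\theta)$-thin, and let $g$ be $b$ or $\theta W_jb$. By Lemma 3.2,
$$\int_0^1e^{-isX_j}Q(g)^2e^{isX_j}ds\equiv Q\Big(\int_0^1g^2\circ\varphi_j^{-s}ds\Big)\le\big(2\theta+O(\Lambda^{-1})\big)I.$$
Lemma 3.1(i) gives $\|Q(g)u\|\le(2\theta^{1/2}+O(\Lambda^{-1/2}))\|u\|_{X_j}$. Also $\theta X_jQ(b)\equiv\theta Q(b)X_j-iQ(\theta W_jb)$ and $\|Q(b)\|\le2+O(\Lambda^{-1})$. Therefore
$$\|Q(b)u\|_{\theta X_j}\le\big(6\theta^{1/2}+O(\Lambda^{-1/2})\big)\|u\|_{X_j}.$$
Since $F^MQ(b_kc_k)\equiv Q(c_k)F^MQ(b_k)$, we obtain
$$\mathcal A(F^MQ(a);X_1,X_2)\le36\sum_k|\gamma_k|(\theta_{1k}\theta_{2k})^{1/2}\mathcal A(F^M;\theta_{1k}X_1,\theta_{2k}X_2)+O(\Lambda^{-1/2}).$$
By the bound on the cost, the main term is at most half the supremum in the proposition.

*The term $a'$.* Let $\ell_t(\zeta)=\sum_{k=0}^N\frac{t^k}{(k+1)!}\zeta_{2^k}$, where $2^k$ is the word of $k$ letters $2$. Let $\ell_t(Z)$ be the same combination of the $Z_{2^k}$. Taylor's formula in (3.1) gives
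$$X_1-X(t)=t\,\ell_t(Z)+O(|t|).$$
Choose $\eta$ so that $\ell_t\ne0$ on $\operatorname{supp}a'$ for $|t|\le\eta$, and put
$$E_t=Q\big(a'|\zeta|^2/\ell_t^2\big)\,\ell_t(Z)L^{-1}.$$
Both $Z_\mu L^{-1}$ and $D_1(Z_\mu L^{-1})=(D_1Z_\mu)L^{-1}-Z_\mu L^{-1}(D_1L)L^{-1}$ are $O(\Lambda^{-1})$. Hence $\|E_t\|+\|D_1E_t\|\lesssim\Lambda^{-1}$. By Lemma 3.2(i),
$$Q(a')\equiv E_t\,\ell_t(Z)\equiv t^{-1}E_t\,(X_1-X(t)).$$
Commuting $X_1$ to the left gives
$$\|\langle X_1\rangle^{-1}Q(a')\langle X(t)\rangle^{-1}\|\lesssim\min\{1,(\Lambda|t|)^{-1}\}.$$
By Lemma 3.1(ii), $\mathcal A(Q(a');X_1,X_2)^2\lesssim\Lambda^{-1}\log\Lambda$. The regular factor $F^M$ changes only the constant.

*The term $a''$.* Write $a''=y_{**}^Mg$ with $g$ smooth. Since $Y_{**}=\Lambda^2L^{-1}$, the hypothesis on $F$ gives
$$F^MQ(a'')\equiv(FY_{**})^MQ(g)\equiv0.\qquad∎$$

### Proof of Proposition 2.5

We use a positive commutator argument, as in [11]. Let $1w$ be elliptic with $\omega(1w)=1$. Then $\alpha<1/2$ and $\omega(w)=1-\alpha$. Put $\theta=\rho^\alpha\ge\lambda^{-1/2}$, $G=Z_w/\lambda$ and $G'=D_1G$, so that $z_w=G/\theta$.

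By (2.1), $[G,G']$ and $[G,F]$ are $O(\lambda^{-1})$. So $R=(z_w+i)^{-1}$ has commutators $O(\lambda^{-1}\theta^{-1})=O(\theta)$ with $G'$ and $F$. Duhamel's formula gives
$$D_1e^{i\tau z_w}=i\tau\theta^{-1}G'e^{i\tau z_w}+O(\tau^2\theta^{-2}\lambda^{-1}).$$
Insert this in $\arctan y=\int_0^\infty e^{-\tau}\tau^{-1}\sin(\tau y)\,d\tau$. Since $\theta^{-2}\lambda^{-1}\le1$ and $D_1G'=O(1)$, we find
$$D_1(G'\arctan z_w)=\theta^{-1}G'^2R^*R+O(1)=\theta^{-1}R^*G'^2R+O(1).$$
For any $B$ we have $|\langle(D_1B)u,u\rangle|\le\|B\|\,\|u\|_{X_1}^2$. Hence $\|G'Ru\|^2\lesssim\theta\|u\|_{X_1}^2$. Using $\Pi_\rho\le R^*R$ and ellipticity,
$$|Fu|_\rho\le\|RFu\|\lesssim\|FRu\|+\theta\|u\|\lesssim\|G'Ru\|+\theta\|u\|\lesssim\theta^{1/2}\|u\|_{X_1}.$$
The second inequality follows by exchanging the two letters. ∎

### Proof of Proposition 2.6

Fix $\rho$ and let $\Lambda=\lambda\rho$. In this proof $D_j$ and regularity refer to the pair $\rho^\alpha X_1,\rho^\beta X_2$, whose commutators are $\Lambda z_w$. Note that $z_w=O(1)$ when $\omega(w)\ge1$. Let each of $\Pi,\Pi'$ be $\Pi_\rho$ or $\Pi_{2\rho}$. Then $\Pi^{-1}=I+\sum_{\omega(w)<1}c_wz_w^2$ with $\frac14\le c_w\le1$, so $z_w\Pi^{1/2}=O(1)$ for every $w$.

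From $D_j\Pi=-\Pi(D_j\Pi^{-1})\Pi$ and $D_jz_w=z_{jw}$ we get $D_w\Pi=\Pi^{1/2}O(1)\Pi^{1/2}$ for all $w$. Thus $\Pi$ is regular, and
$$\|\Pi u\|_{\rho^\alpha X_1}\lesssim|u|_\rho+\rho^\alpha\|X_1u\|,\qquad\|\Pi v\|_{\rho^\beta X_2}\lesssim|v|_\rho+\rho^\beta\|X_2v\|.\tag{3.6}$$

If $B$ is regular, then $[z_w,B]=O(\Lambda^{-1})$. This has two consequences. First, $\|\Pi^{-1/2}B^*u\|\lesssim\|\Pi^{-1/2}u\|$, and by duality $|Bu|_\rho\lesssim|u|_\rho$. Since $\Gamma_\rho=\Pi_\rho^{1/2}O(1)\Pi_\rho^{1/2}$, this proves the second part of (2.8). Secondly, $[\Pi,B]=\Pi^{1/2}O(\Lambda^{-1})\Pi^{1/2}$. So reordering a product of factors $F,\Pi,\Pi'$ produces an error $\mathcal E$ with
$$|\langle\mathcal Eu,v\rangle|\lesssim\Lambda^{-1}|u|_\rho|v|_\rho.\tag{3.7}$$

We now apply Theorem 2.1 to $F'=F(I-\Pi')$, with parameter $\Lambda$. Let $w_+,w_-$ be elliptic words of weight $1$ whose degrees lie on opposite sides of the diagonal. Since $F'=(I-\Pi')F+O(\Lambda^{-1})$,
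$$\Lambda\|F'u\|\lesssim\|\Lambda z_{w_\pm}u\|+\|u\|.$$
Also $I-\Pi'=\Pi'\sum_{\omega(w)<1}c_wz_w^2$. So for each $u$ there is a word $w$ with $\omega(w)<1$ and $\Lambda\|F'u\|\lesssim\|\Lambda z_wu\|$.

The convex hull of $\deg w$, $\deg w_+$ and $\deg w_-$ contains a diagonal point $(\Delta_w,\Delta_w)$ strictly below the line $\alpha a+\beta b=1$. There are only finitely many such $w$, so $\Delta'=\max_w\Delta_w<1/(2\kappa)$. By (2.3), condition (2.2) holds for $F'$ with $\Delta'$, where $N_0$ is the greatest length of a word of weight $\le1$. Fix $\kappa'$ with $\kappa<\kappa'<1/(2\Delta')\le1/2$. Theorem 2.1 provides $M$ such that
$$\mathcal A(F'^M;\rho^\alpha X_1,\rho^\beta X_2)\lesssim\Lambda^{-\kappa'}.\tag{3.8}$$

We have $\Gamma_{2\rho}-\Gamma_\rho=\Gamma_{2\rho}(I-\Gamma_\rho)-(I-\Gamma_{2\rho})\Gamma_\rho$. The polynomial $1-(1-y^2)^M$ is divisible by $y^2$, and $(1-y^2)^M$ is divisible by $(1-y)^M$. So, up to errors of the form (3.7), $F^M(\Gamma_{2\rho}-\Gamma_\rho)$ is a sum of two terms $\Pi F'^MB\Pi$ with $B$ regular. Now (2.9) follows from (3.6) and (3.8).

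For $\rho=1$ and $\Pi'=\Pi_1$ we have $F^M(I-\Gamma_1)=F'^M(I+\Pi_1)^M+O(\lambda^{-1})$. Thus (3.8) also gives the first part of (2.8). ∎

## 4. One-sided type $r$ singularities

Greenleaf and Seeger used a $TT^*$ argument to reduce one-sided type $r$ to two-sided type $r-1$ when $h$ vanishes simply ([7], [8], [9, §4]). We apply their idea to the operators (2.7), where no condition on $dh$ is needed.

**Proof of Theorem 1.2.** After localizing and possibly taking adjoints, we may assume that $\pi_R$ has type exactly $r$ at $P=0$. The case $r=0$ is [10], and $r=1$ is the one-sided fold theorem of [6]. So let $r\ge2$. Choose $\chi$ in (2.7) so that $q_{1^r}\ne0$ on its support.

Let $\Psi$ be the class of operators $\operatorname{Op}(a)$ for which $a$ and each of its derivatives are bounded, uniformly in $\lambda$ and $|t|\le1$. Then $D_j\Psi\subset\Psi$ and $\lambda[\Psi,\Psi]\subset\Psi$. By Egorov's theorem [21, §11.1], also $e^{tD_2}\Psi\subset\Psi$. Hence (3.1) gives
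$$X(t)=X_1-\lambda tB_t,\qquad B_t\in\lambda^{-1}Z+t\Psi.$$

We use a tilde for objects attached to the pair $X_1,X(t)$. Then
$$\widetilde D_1=D_1,\qquad\widetilde D_2=D_1-it\lambda[B_t,\cdot\,],\qquad\widetilde Z=-\lambda t\,D_1B_t.$$
So $F$ is regular for this pair, and by induction on $|w|$,
$$\widetilde Z_w\in-\lambda t\big(\lambda^{-1}Z_{1^{|w|+1}}+t\Psi\big).$$
In particular $\widetilde Z_w=O(\lambda|t|)$. If $|w|=r-1$ and $0<|t|\le\eta$, with $\eta$ small and $\lambda$ large, the symbol of $\widetilde Z_w/(\lambda t)$ is bounded away from zero on $\operatorname{supp}\chi$. Thus $1^{r-1}$ and $2^{r-1}$ are elliptic, with $\lambda|t|$ in place of $\lambda$.

These words have degrees $(r,1)$ and $(1,r)$. Theorem 2.2 with $\alpha=\beta=1/(r+1)$ yields
$$\mathcal A(F^M;X_1,X(t))\lesssim(\lambda|t|)^{-1/(r+1)},\qquad0<|t|\le\eta,$$
the range $\lambda|t|<2$ being trivial. By Lemma 3.1(ii), $\mathcal A(F^M;X_1,X_2)^2\lesssim\lambda^{-1/(r+1)}$. Lemma 2.3 completes the proof. ∎

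## 5. Lower bounds

We need symplectic coordinates adapted to the brackets of $p_1$ and $p_2$. Reductions of this kind go back to Nourrigat [14]. We prove the weighted version used here.

**Lemma 5.1.** *Assign positive weights to finitely many real smooth germs at $0\in T^*\mathbb R^m$. By a bracket we mean one of these germs or an iterated Poisson bracket of them, with the sum of the weights. Suppose that every bracket of weight $<1$ vanishes at $0$. Let $\theta$ be the minimum of $1/2$ and the weights of the brackets with nonzero differential at $0$.*

*Then there are symplectic coordinates $(y,\eta)$ centered at $0$ and numbers $\theta_j\in[\theta,1/2]$ with the following property. If $y_j$ has degree $\theta_j$ and $\eta_j$ has degree $1-\theta_j$, then the Taylor series of a bracket of weight $\omega$ contains only monomials of degree $\ge1-\omega$.*

*Proof.* If $\theta=1/2$, which includes the case $m=0$, any symplectic coordinates will do, with all $\theta_j=1/2$. Otherwise we use induction on $m$. By Darboux's theorem we may take $\eta_1$ to be a bracket of weight $\theta$. Put $\theta_1=\theta$. For each bracket $g$ of weight $<1$, let $\tilde g=g|_{y_1=\eta_1=0}$, with the same weight. We claim that the $\tilde g$ satisfy the hypothesis on $T^*\mathbb R^{m-1}$.

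Adjoin $y_1$ to the original family, with weight $1-\theta>1/2$. A new bracket of weight $<1$ contains $y_1$ once. So it is $y_1$ itself, or a combination of terms $H_{g_1}\cdots H_{g_k}y_1$ in which $g_1$ has weight $<\theta$. It vanishes at $0$, because $dg_1(0)=0$.

Give a product of brackets of the enlarged family, with weights $\omega_i$, the *order* $\sum(1-\omega_i)$. A product of positive order vanishes at $0$. The Poisson bracket of products of orders $e$ and $e'$ is a sum of products of order $e+e'-1$. Since $\partial_{y_1}=H_{\eta_1}$ and $\partial_{\eta_1}=-H_{y_1}$, Taylor's formula
$$\tilde g\sim\sum_{i,k}\frac{(-y_1)^i(-\eta_1)^k}{i!\,k!}\,\partial_{y_1}^i\partial_{\eta_1}^kg$$
expresses $\tilde g$ through products of order $1-\omega$, where $\omega$ is the weight of $g$, up to a remainder vanishing to arbitrarily high order at $0$. The claim follows.

Brackets of the $\tilde g$ of weight $<\theta$ are built from germs with zero differential at $0$, so they too have zero differential there. The induction hypothesis therefore supplies the remaining coordinates, with $\theta_j\ge\theta$.

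Now let $g$ have weight $\omega<1$. A monomial of $g$ without $\eta_1$ is $y_1^i$ times a monomial of $H_{\eta_1}^ig|_{y_1=\eta_1=0}$. Its degree is at least $i\theta+(1-\omega-i\theta)=1-\omega$. A monomial containing $\eta_1$ has degree $\ge1$, unless it is $\eta_1$ itself. That monomial occurs only if $\omega\ge\theta$, and then $1-\theta\ge1-\omega$. ∎

**Proof of Theorem 1.3(iii).** Let $\alpha,\beta>0$ be such that $\alpha a+\beta b\ge1$ on $\mathcal N(P)$. The infimum of $\alpha+\beta$ over such pairs is $1/\Delta$. It is attained if $(\Delta,\Delta)$ is a vertex or lies on a compact edge. So it suffices to prove
$$\|T_\lambda\|\gtrsim\lambda^{-n/2-(\alpha+\beta)/2}.\tag{5.1}$$

By (2.5), Lemma 5.1 applies to $p_1,p_2$ with weights $\alpha,\beta$. Let $U$ be a unitary operator quantizing the change of coordinates [21, §11.2]. This means that for $a$ supported near $0$, $U^*\operatorname{Op}(a)U$ is the quantization of $a$ in the variables $(y,\eta)$, up to $O(\lambda^{-1})$.

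Let $\phi_0$ be the $L^2$-normalized multiple of $\exp(-\sum\lambda^{2\theta_j}y_j^2)$. A monomial of degree $e$ in $y$ and $-i\lambda^{-1}\partial_y$ maps $\phi_0$ to a function of norm $O(\lambda^{-e})$. Put $\phi=\operatorname{Op}(\chi)U\phi_0$, with $\chi$ as in (2.7) and supported in the coordinate chart. Taylor's formula and Lemma 5.1 give
$$\|\phi\|\lesssim1,\qquad\|\lambda\operatorname{Op}(p_1)\phi\|\lesssim\lambda^\alpha,\qquad\|\partial_t\phi\|\lesssim\lambda^\beta.$$

Let $S$ act on $L^2(\mathbb R^{d+1})$ as $S_{s,t}$ for each $(s,t)$, and put $\psi=S^*\phi$. By (2.6), and since $\phi_0$ concentrates at the origin of phase space,
$$\|\partial_s\psi\|\lesssim\lambda^\alpha,\qquad\langle S\psi,\phi\rangle\to c(0)>0.$$

Tile the $(s,t)$-plane by rectangles $I\times J$ with $|I|=\delta\lambda^{-\alpha}$ and $|J|=\delta\lambda^{-\beta}$. Let $\psi'$ be obtained by averaging $\psi$ in $s$ over each $I$, and $\phi'$ by averaging $\phi$ in $t$ over each $J$. Poincaré's inequality gives $\|\psi-\psi'\|+\|\phi-\phi'\|\lesssim\delta$. So $|\langle S\psi',\phi'\rangle|\ge c(0)/2$ for a fixed small $\delta$ and all large $\lambda$.

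On each rectangle, $\psi'$ is a function $f(z',t)$ and $\phi'$ is a function $g(x',s)$. The rectangle contributes $\lambda^{n/2}\langle T_\lambda(1_Jf),1_Ig\rangle$ to $\langle S\psi',\phi'\rangle$. In absolute value this is at most
$$\lambda^{n/2}\|T_\lambda\|\,(|I||J|)^{-1/2}\,\|1_{I\times J}\psi'\|\,\|1_{I\times J}\phi'\|.$$
Summing by the Cauchy–Schwarz inequality gives (5.1). ∎
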